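\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Hs}{\mathcal{H}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\ot}{\,\overline{\otimes}\,}
\newcommand{\norm}[1]{\|#1\|}
\DeclareMathOperator{\Lat}{Lat}
\DeclareMathOperator{\Hlat}{Hlat}

\newtheorem{teo}{Theorem}[section]
\newtheorem{prop}[teo]{Proposition}
\newtheorem{lem}[teo]{Lemma}
\newtheorem{question}{Question}

\begin{document}

\title[Typical quasinilpotent operators]{Invariant subspaces of typical quasinilpotent operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The quasinilpotent elements of a factor form a Baire space in the operator norm. We study the invariant subspace problem for a typical element of this space, and show that the answer depends on the factor. In the hyperfinite $\mathrm{II}_1$ factor, and in every McDuff factor, a typical quasinilpotent operator has a continuous chain of hyperinvariant subspaces, and it also has incomparable ones. In $\mathcal{B}(\Hs)$ and in the free group factors, its invariant projections form a single chain isomorphic to $[0,1]$, and all of them are hyperinvariant. In the factor of an explicit right-angled Artin group, a typical quasinilpotent operator has no invariant projection other than $0$ and $1$.
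\end{abstract}

\maketitle

\section{Introduction}

Let $\M$ be a factor on a separable infinite dimensional Hilbert space $\Hs$, and let $T\in\M$. A projection $p$ is invariant for $T$ if $(1-p)Tp=0$. It is hyperinvariant if it is invariant for all the operators in $\mathcal{B}(\Hs)$ that commute with $T$. We write $\Lat(T)$ for the set of invariant projections that belong to $\M$, and $\Hlat(T)$ for the set of hyperinvariant projections. By the bicommutant theorem, $\Hlat(T)\subseteq\Lat(T)$. The invariant and the hyperinvariant subspace problems for $\M$ ask whether these sets contain something besides $0$ and $1$ when $T$ is not a scalar.

For $\mathrm{II}_1$ factors, Haagerup and Schultz \cite{HS} proved that the answer is yes unless the Brown measure of $T$ is a point mass. Their theorem gives no information on quasinilpotent operators, and these have been studied through examples. Dykema and Haagerup \cite{DH} found a continuous chain of hyperinvariant subspaces for the quasinilpotent DT-operator. Tucci \cite{Tu} introduced a family of quasinilpotent generators of the hyperfinite $\mathrm{II}_1$ factor $\mathcal{R}$, showed that the construction of \cite{DH} yields only trivial subspaces for those with geometric coefficients, and proposed them as possible counterexamples. Counterexamples were finally obtained in 2026. There are non-zero quasinilpotent operators without non-trivial hyperinvariant subspaces \cite{O1}, quasinilpotent operators in $\mathcal{R}$ with $\Lat(T)=\{0,1\}$ \cite{O2}, and quasinilpotent operators on $\Hs$ without any non-trivial invariant subspace \cite{QQ}.

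In this paper we ask which behavior is the rule and which is the exception. The set $\Q=\Q(\M)$ of quasinilpotent elements is a $G_\delta$ subset of $\M$ for the operator norm, so it is a Baire space. We say that a \emph{typical} quasinilpotent operator has a property if the property holds on a dense $G_\delta$ subset of $\Q$. We prove the following.

\begin{enumerate}
\item If $\M=\mathcal{R}$, or more generally if $\M$ is a McDuff $\mathrm{II}_1$ factor, then a typical $T\in\Q$ has an increasing family of hyperinvariant projections $p_t$ with $\tau(p_t)=t$ for all $t\in[0,1]$. Moreover $\Lat(T)=\Hlat(T)$, and this lattice is not totally ordered (Theorem \ref{mcduff}).

\smallskip
\item If $\M=\mathcal{B}(\Hs)$, or if $\M$ is a free group factor, then for a typical $T\in\Q$ the lattice $\Lat(T)=\Hlat(T)$ is order isomorphic to $[0,1]$, as it is for the Volterra operator. The same holds in any tracial free product of a $\mathrm{II}_1$ factor with a diffuse algebra (Theorems \ref{bh} and \ref{free}).

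\smallskip
\item Let $G$ be the group with generators $a_n,b_n$ $(n\geq1)$ and the relations that $a_n$ commutes with $a_m$ and $b_m$ for $m<n$. In the $\mathrm{II}_1$ factor $\M=L(G)$, a typical $T\in\Q$ has $\Lat(T)=\{0,1\}$ (Theorem \ref{none}).
\end{enumerate}

So the quasinilpotent counterexamples form a meagre set in $\Q(\mathcal{R})$ and in $\Q(\mathcal{B}(\Hs))$, and a comeagre set in $\Q(L(G))$. We do not use \cite{O1,O2,QQ}, so (3) is also a new proof that the hyperinvariant subspace problem has a negative answer. Being category statements, our results do not decide the problem for any particular operator.

Category methods have been used in this area before. Herrero \cite{He} showed that a typical quasinilpotent operator on $\Hs$ has a dense similarity orbit in $\Q$. Grivaux, Matheron and Menet \cite{GMM} studied invariant subspaces of typical contractions in the strong operator topologies, where the spectrum is large. Fang and Hadwin \cite{FH} showed that every operator in a $\mathrm{II}_1$ factor has a continuous chain of invariant projections in the ultrapower. The difficulty in our setting is to decide whether almost invariant projections can be made to converge in $\M$ itself. In each of the three cases this is governed by the central sequences of $\M$.

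In section $\S3$ we show that the operators similar to a Jordan block with uniform multiplicity are dense in $\Q$. In section $\S4$ we use central sequences of matrix algebras to show that the kernels of their powers survive small perturbations, and we deduce (1). Section $\S5$ deals with $\mathcal{B}(\Hs)$. In section $\S6$ we construct nilpotent operators in amalgamated free products whose invariant projections all lie near a prescribed abelian algebra. This completes the proof of (2). In section $\S7$ we take that algebra to be almost central and obtain (3).

\section{Notation and Preliminaries}

Throughout, $\M\subseteq\mathcal{B}(\Hs)$ is either $\mathcal{B}(\Hs)$ or a $\mathrm{II}_1$ factor with trace $\tau$. We fix a free ultrafilter $\omega$ on $\mathbb{N}$. For a tracial von Neumann algebra, $\M^\omega$ is the tracial ultrapower and $E_B$ is the trace preserving conditional expectation onto a subalgebra $B$.

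\subsection{Projections}
Fix a faithful normal state $\varphi$ on $\M$, equal to $\tau$ in the finite case. The metric $d(p,q)=\varphi((p-q)^2)^{1/2}$ on the projections of $\M$ is complete and separable, and it induces the strong operator topology. In the finite case $d(p,q)=\norm{p-q}_2$. We write $p^\perp=1-p$. A \emph{chain} is a totally ordered set of projections.

For $X$ invertible, let $X\cdot p=Xp(pX^*Xp)^{-1}pX^*$ be the projection onto the range of $Xp$. This is an order preserving action, and it carries $\Lat(T)$ onto $\Lat(XTX^{-1})$. In a tracial algebra it preserves the trace, and
\begin{equation}\label{lip}
\begin{aligned}
\norm{X\cdot p-X\cdot q}_2&\leq\norm{X}\norm{X^{-1}}\norm{p-q}_2,\\
\norm{X\cdot p-p}_2&\leq\sqrt2\,\norm{X^{-1}}\norm{p^\perp Xp}_2.
\end{aligned}
\end{equation}
Both inequalities follow from $X\cdot p=XpX^{-1}(X\cdot p)$ and $\norm{p-q}_2^2=\norm{q^\perp p}_2^2+\norm{p^\perp q}_2^2$.

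For a non-empty set $\cC$ of projections of $\M$, put
$$\rho(T,\cC):=\lim_{\eta\to0}\,\sup\{d(p,\cC)\,:\,p\in\M\text{ a projection},\ \norm{p^\perp Tp}<\eta\}.$$
The following properties are immediate from the definition and (\ref{lip}). The last two refer to the finite case.
\begin{enumerate}
\item[(a)] The function $T\mapsto\rho(T,\cC)$ is upper semicontinuous in norm.
\item[(b)] $\rho(T,\cC)\leq\rho(f(T),\cC)$ for every polynomial $f$.
\item[(c)] $\rho(XTX^{-1},X\cdot\cC)\leq\norm{X}\norm{X^{-1}}\rho(T,\cC)$.
\item[(d)] If every $T$-invariant projection of $\M^\omega$ is within $\delta$ of a projection represented by a sequence in $\cC$, then $\rho(T,\cC)\leq\delta$.
\end{enumerate}

To measure hyperinvariance, fix an orthonormal basis $\{\xi_i\}$ of $\Hs$ and put
$$\gamma(T,p):=\sup_{W}\sum_{i,j}2^{-i-j}|\langle Wp\xi_i,p^\perp\xi_j\rangle|,$$
where $W$ runs over the contractions in $\mathcal{B}(\Hs)$ that commute with $T$. By weak compactness of the unit ball, $T\mapsto\gamma(T,p)$ is upper semicontinuous in norm. It vanishes when $p\in\Hlat(T)$. Conversely, if $p_n\to p$ strongly and $\gamma(T,p_n)\to0$, then $p\in\Hlat(T)$.

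\subsection{Category}
We use two facts that hold in every topological space \cite[\S8]{Ke}. The first is the Banach category theorem: a set which is comeagre in each member of a family of open sets is comeagre in their union. The second concerns the Banach--Mazur game, in which two players alternately choose the terms of a decreasing sequence of non-empty open sets. If the second player can force the intersection to be contained in a given set, then that set is comeagre.

\subsection{Amalgamated free products}
Let $\M=\M_1*_B\M_2$ be a tracial amalgamated free product. Let $W_i$ be the orthogonal projection of $L^2(\M)$ onto the closed span of the reduced words whose first and last letters are in $\M_i\ominus B$. Let $\mathcal{X}_i$ be the set of all $(x_n)\in\M^\omega$ with $\lim_\omega\norm{x_n-W_ix_n}_2=0$.

\begin{teo}[Houdayer--Ioana \cite{HI}]\label{HI}
The expectation $E_{B^\omega}$ vanishes on every product whose factors are taken alternately from $\mathcal{X}_1$ and $\mathcal{X}_2$.
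\end{teo}

This is a consequence of the theorem of Mei and Ricard \cite{MR} that $W_i$ is bounded on $L^s(\M)$ for $1<s<\infty$. Interpolation gives $\lim_\omega\norm{x_n-W_ix_n}_s=0$ for all such $s$, and then H\"older's inequality applies.

\section{Jordan Operators}

All systems of matrix units will be unital. Given matrix units $\{e_{ij}\}_{i,j=1}^k$ in $\M$ with $k\geq2$, we call $J=\sum_{i<k}e_{i,i+1}$ their \emph{Jordan block}. A \emph{Jordan operator of order $k$} is an operator $T=XJX^{-1}$ with $X\in\M$ invertible. We write $\K(T)$ for the chain of projections onto $\ker T^j$, $0\leq j\leq k$. They are hyperinvariant, and in the finite case their traces are $j/k$.

If $S$ commutes with the matrix units, we put $J[S]:=J+e_{k1}S$. Then
\begin{equation}\label{root}
J[S]^k=S\qquad\text{and}\qquad\norm{J[S]-J}\leq\norm{S}.
\end{equation}

For $\mathcal{B}(\Hs)$ the next lemma is a theorem of Apostol and Voiculescu \cite{AV}. The proof below starts from Rota's similarity \cite{Ro}.

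\begin{lem}\label{nil}
In any von Neumann algebra, a quasinilpotent operator $T$ is a norm limit of nilpotent operators.
\end{lem}

\begin{proof}
Let $\varepsilon>0$ and $X=(\sum_{n\geq0}\varepsilon^{-2n}T^{*n}T^n)^{1/2}\geq1$. Then $T^*X^2T\leq\varepsilon^2X^2$, so $\norm{XTX^{-1}}\leq\varepsilon$. Let $e_j$ be the spectral projection of $X$ for $[2^j,2^{j+1})$, and let $Y=\sum_j2^je_j$, a finite sum. The operator $S=YTY^{-1}$ has norm at most $2\varepsilon$, and $e_iTe_j=2^{j-i}e_iSe_j$. Summing along diagonals we get $\norm{\sum_{i\geq j}e_iTe_j}\leq4\varepsilon$. The remaining part $\sum_{i<j}e_iTe_j$ is nilpotent.
\end{proof}

Suppose that $T$ is strictly upper triangular with respect to some matrix units, and that its entries just above the diagonal are invertible. Then $X=\sum_iT^{k-i}e_{ki}$ is upper triangular with invertible diagonal, and $TX=XJ$. Hence $T$ is a Jordan operator, and $\K(T)$ consists of the projections $e_{11}+\dots+e_{jj}$. We use this in the next two proofs.

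\begin{prop}\label{dense}
Let $\M$ be a $\mathrm{II}_1$ factor, $T\in\Q$, $\delta>0$, and let $\cC\subseteq\Lat(T)$ be a finite chain. There is a Jordan operator $T'$ of order greater than $1/\delta$ such that $\norm{T'-T}<\delta$ and every member of $\cC$ is within $\delta$ of $\K(T')$.
\end{prop}

\begin{proof}
Apply Lemma \ref{nil} to the diagonal blocks of $T$ determined by $\cC$. This gives $T_1$ close to $T$ and a chain $0=q_0<\dots<q_m=1$ containing $\cC$ such that $T_1q_i=q_{i-1}T_1q_i$.

Next we make the traces rational. For $0<i<m$ choose a projection $x_i\leq q_i-q_{i-1}$ such that $\tau(q_i-x_i)$ is rational and $\tau(x_i)$ is smaller than both $\delta^2$ and $\frac13\min_j\tau(q_j-q_{j-1})$. Put $x_m=0$. The projection
$$(q_{i+1}-q_i-x_{i+1})\wedge\ker(x_iT_1)$$
has positive trace, so it has a subprojection $y_i$ with $\tau(q_i+y_i)$ rational. Since $x_iT_1y_i=0$, the operator $T_1$ is strictly upper triangular with respect to the chain
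$$0\leq q_1-x_1\leq q_1+y_1\leq q_2-x_2\leq\dots\leq1.$$
Refine it to a chain with steps of equal trace $1/k<\delta$, and choose corresponding matrix units. Invertible elements are dense in a finite von Neumann algebra, so a small perturbation makes the entries just above the diagonal invertible.
\end{proof}

\begin{prop}\label{densebh}
The Jordan operators are dense in $\Q(\mathcal{B}(\Hs))$.
\end{prop}

\begin{proof}
By Lemma \ref{nil} it is enough to approximate an operator $T$ with $T^{k-1}=0$. By Voiculescu's theorem \cite{Vo}, $T$ is a norm limit of operators unitarily equivalent to $T\oplus T_e$, where $T_e$ is an infinite multiple of the image of $T$ in a unital representation of $C^*(1,T)$ that annihilates its compact operators. We may replace $T_e$ by any finite number of copies of itself.

The operator $T_e$ is strictly upper triangular with respect to $m$ infinite dimensional blocks, where $1\leq m\leq k-1$. For each subset $I\subset\{1,\dots,k\}$ with $m$ elements, take a copy of $T_e$ and put its blocks, in order, in the positions $I$. Put the blocks of $T$ in the first $k-1$ positions. The direct sum is a strictly upper triangular $k\times k$ operator matrix. For any two positions, some $I$ contains the first and omits the second. So each entry just above the diagonal has infinite dimensional kernel and cokernel, and is therefore a norm limit of invertible operators.
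\end{proof}

\section{The Hyperfinite $\mathrm{II}_1$ Factor}

In this section $\M$ is a McDuff factor, that is, a $\mathrm{II}_1$ factor isomorphic to $\M\ot\mathcal{R}$.

\begin{teo}\label{mcduff}
A typical $T\in\Q(\M)$ has the following properties.
\begin{enumerate}
\item There is an increasing family $\{p_t\}_{0\leq t\leq1}$ in $\Hlat(T)$ with $\tau(p_t)=t$.
\item $\Lat(T)=\Hlat(T)$.
\item $\Lat(T)$ is not a chain.
\end{enumerate}
\end{teo}

We begin with a fact about matrices. Let $J\in M_k(\C)$ be the Jordan block, and let $P_j$ be the projection onto the span of the first $j$ vectors of the standard basis $e_1,\dots,e_k$.

\begin{lem}\label{flip}
For every $\delta>0$ there is an invertible $g=\sum_{a=0}^{k-1}J^a\otimes c_a$ in $M_k(\C)\otimes M_k(\C)$ such that $\norm{g\cdot(1\otimes P_j)-P_j\otimes1}<\delta$ for all $j$.
\end{lem}

\begin{proof}
Let $\zeta$ be a primitive $k$-th root of unity, $x=J\otimes1$ and $y=\mathrm{diag}(\zeta,\dots,\zeta^k)\otimes J$. Put $z=x+\eta y$ with $\eta>0$. Since $xy=\zeta yx$, the $q$-binomial formula gives $z^k=x^k+\eta^ky^k=0$. Define
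$$g_0(e_i\otimes e_j)=z^{k-i}(e_k\otimes e_j),\qquad g_1(e_i\otimes e_j)=z^{k-i}(e_j\otimes e_k).$$
Then $g_0x=zg_0$ and $g_1x=zg_1$, and $g_0\to1$ as $\eta\to0$.

The range $E_j$ of $P_j\otimes1$ is invariant for $z$. On $E_j/E_{j-1}$ the operator $z$ acts as $\eta\zeta^jJ$, with cyclic vector $e_j\otimes e_k$. Hence $g_1$ maps the range of $1\otimes P_j$ onto $E_j$. For small $\eta$ the operator $g=g_0^{-1}g_1$ therefore satisfies the inequality. It commutes with $x$, so it has the stated form.
\end{proof}

\begin{prop}\label{stable}
Let $T$ be a Jordan operator and $\delta>0$. There is a neighborhood $\cO$ of $T$ such that every Jordan operator $T'\in\cO$ has a finite chain $\cC\subseteq\Lat(T')$ with $d(q,\cC)<\delta$ for all $q\in\K(T)$.
\end{prop}

\begin{proof}
By (\ref{lip}) we can assume that $T=J$ is a Jordan block of order $k$. Take the matrices $c_a$ of Lemma \ref{flip} for $\delta/2$, and note that $c_0$ is invertible.

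Let $T'=YJ'Y^{-1}$ be a Jordan operator of any order. Since $\M$ is McDuff, there are unital $*$-embeddings $\pi_n:M_k(\C)\to\M$ whose ranges commute with the matrix units of $J'$ and which define an embedding $\pi:M_k(\C)\to\M'\cap\M^\omega$. The operators $V_n=Y\sum_aJ'^a\pi_n(c_a)$ are invertible, with uniform bounds, and $T'V_n=V_nJ'$. So for each $n$ the projections $p_{n,j}=V_n\cdot\pi_n(P_j)$ form a chain in $\Lat(T')$.

In $\M^\omega$ the operator $Y$ commutes with the range of $\pi$. Hence the sequence $(p_{n,j})_n$ represents
$$g(T')\cdot\pi(P_j),\qquad\text{where}\quad g(S):=\sum_aS^a\pi(c_a).$$
By Lemma \ref{flip}, $g(J)\cdot\pi(P_j)$ is within $\delta/2$ of the projection onto $\ker J^j$. Moreover $\norm{g(J)^{-1}}=\norm{g^{-1}}$ and $\norm{g(T')-g(J)}\leq\sum_a\norm{c_a}\norm{T'^a-J^a}$. Thus, if $T'$ lies in a neighborhood of $J$ that depends only on $g$ and $\delta$, the chain $\{p_{n,j}\}_j$ works for a suitable $n$.
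\end{proof}

\begin{prop}\label{game}
Let $T_0$ be a Jordan operator and $\delta>0$. There is a neighborhood $\cO_0$ of $T_0$ in $\Q$ in which a typical operator has an increasing family of hyperinvariant projections $p_t$, with $\tau(p_t)=t$ for $t\in[0,1]$, such that $d(q,p_{\tau(q)})<\delta$ for all $q\in\K(T_0)$.
\end{prop}

\begin{proof}
Fix $\delta_n>0$ with $6\sum_{n\geq0}\delta_n<\delta^2$. For a Jordan operator $T_n$, call an open neighborhood $\cO_n\subseteq\Q$ \emph{admissible} if it satisfies Proposition \ref{stable} for $T_n$ and $\delta_n$, and if
\begin{equation}\label{adm}
\gamma(S,q)<\delta_n\qquad\text{for all }S\in\cO_n,\ q\in\K(T_n).
\end{equation}
All small neighborhoods are admissible. Choose an admissible $\cO_0$, and play the Banach--Mazur game in it.

Suppose that $T_n$ and $\cO_n$ have been chosen, and that the first player picks $\mathcal{U}\subseteq\cO_n$. This set contains a Jordan operator, which has a finite invariant chain approximating $\K(T_n)$ within $\delta_n$. Proposition \ref{dense} then gives a Jordan operator $T_{n+1}\in\mathcal{U}$, of order $k_{n+1}>1/\delta_n$, such that every member of $\K(T_n)$ is within $2\delta_n$ of $\K(T_{n+1})$. The second player answers with an admissible $\cO_{n+1}\subseteq\mathcal{U}$.

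Let $p_n(t)$ be the largest member of $\K(T_n)$ with trace at most $t$. We have $\norm{\cdot}_1\leq\norm{\cdot}_2$, and $\norm{p-q}_1=|\tau(p)-\tau(q)|$ for comparable projections. Therefore
$$\norm{p_{n+1}(t)-p_n(t)}_1\leq5\delta_n+|\tau(p_n(t))-t|.$$
The last term is at most $\delta_{n-1}$ when $n\geq1$. It vanishes when $n=0$ and $t\in\tau(\K(T_0))$. So $p_n(t)$ converges to a projection $p_t$ of trace $t$, and these projections increase with $t$. For $q\in\K(T_0)$ we get $\norm{q-p_{\tau(q)}}_2^2\leq\norm{q-p_{\tau(q)}}_1<\delta^2$. By (\ref{adm}), each $p_t$ is hyperinvariant for every $S\in\bigcap_n\cO_n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mcduff}]
Part (1) follows from Propositions \ref{dense} and \ref{game} and the Banach category theorem.

For (2), let $U$ run over a countable base of the space of projections. Let $D_U$ and $H_U$ be the sets of $T\in\Q$ for which $\Lat(T)$, respectively $\Hlat(T)$, meets $U$. Let $\cO_U$ be the largest open set in which $H_U$ is comeagre. The same two propositions give $D_U\subseteq\overline{\cO_U}$, so $D_U\setminus H_U$ is meagre. Hence $\Hlat(T)$ is dense in $\Lat(T)$ for a typical $T$. It is also closed.

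For (3), let $T_0=XJX^{-1}$ be a Jordan operator, and let $f\neq0,1$ be a projection commuting with the matrix units. Then $X\cdot e_{11}\in\K(T_0)$ and $X\cdot f\in\Lat(T_0)$ are incomparable. They have basic neighborhoods $U$ and $U'$ such that no member of $U$ is comparable with a member of $U'$. By Proposition \ref{game}, $T_0\in\cO_U$, and we have just seen that $T_0\in\overline{\cO_{U'}}$. So $T_0$ is in the closure of the open set $\cO_U\cap\cO_{U'}$, in which a typical operator satisfies (3). The Jordan operators are dense, and the result follows.
\end{proof}

\section{Unicellular Operators}

An operator on $\Hs$ is unicellular if its invariant subspaces are totally ordered.

\begin{teo}\label{bh}
A typical $T\in\Q(\mathcal{B}(\Hs))$ is unicellular. More precisely, $\Lat(T)=\Hlat(T)$ is order isomorphic to $[0,1]$.
\end{teo}

The following criterion applies to $\mathcal{B}(\Hs)$ and to $\mathrm{II}_1$ factors.

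\begin{lem}\label{narrow}
Assume that for every $\delta>0$ the set of $T\in\Q$ such that $\rho(T,\cC)<\delta$ for some chain $\cC$ is dense in $\Q$. Then for a typical $T\in\Q$ the map $\varphi:\Lat(T)\to[0,1]$ is an order isomorphism, and every sequence of projections with $\norm{p_n^\perp Tp_n}\to0$ has a subsequence converging to a member of $\Lat(T)$.
\end{lem}

\begin{proof}
These sets are open. So a typical $T$ has chains $\cC_m$ with $\rho(T,\cC_m)<1/m$ for all $m$. On a chain $d(p,q)^2=|\varphi(p)-\varphi(q)|$, so chains are totally bounded. A diagonal argument now gives the statement on subsequences. Any two members of $\Lat(T)$ are limits of comparable pairs, so they are comparable. As $\varphi$ is faithful, it is strictly increasing on $\Lat(T)$.

Finally let $t\in[0,1]$, and let $T_n\to T$ be Jordan operators. Every projection lying between two consecutive members of $\K(T_n)$ is invariant for $T_n$. Thus there are $p_n\in\Lat(T_n)$ with $\varphi(p_n)=t$. A limit point of this sequence is a projection $p\in\Lat(T)$ with $\varphi(p)=t$.
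\end{proof}

\begin{proof}[Proof of Theorem \ref{bh}]
Let $T=X(J\otimes1)X^{-1}$ be a Jordan operator on $\Hs=\C^k\otimes K$, and let $\delta>0$. For a closed subspace $L\subseteq K$, let $Q(L)$ be the projection onto $X(\C^k\otimes L)$, and put $\psi(L)=\varphi(Q(L))$. The function $\psi$ is increasing, and it is continuous along monotone sequences of subspaces.

Take a continuous chain of subspaces from $0$ to $K$. Choose finitely many of its members, from $0$ to $K$, with increments of $\psi$ smaller than $\delta$. Approximate them from inside, within $\delta$ for $\psi$, by an increasing family of finite dimensional subspaces, and choose an orthonormal basis $\{f_i\}$ of $K$ adapted to this family. Let $L_i=\mathrm{span}\{f_1,\dots,f_i\}$, with $L_i=0$ for $i\leq0$. Then $\psi(L_i)-\psi(L_{i-1})<2\delta$ for all $i$, and $\psi(L_m)>1-\delta$ for some $m$. Now choose $n>m$ such that
$$\psi(L_i+L_n^\perp)<\psi(L_i)+\delta\qquad(i\leq n).$$
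This is automatic for $i\geq m$, and for $i<m$ it holds when $n$ is large.

Let $Sf_{i+1}=f_i$ for $1\leq i<n$, and let $S$ vanish on the other basis vectors. For $\varepsilon>0$ put $T_1=J\otimes1+\varepsilon e_{k1}\otimes S$. By (\ref{root}), $T_1^k=\varepsilon\otimes S$, and so $T'=XT_1X^{-1}$ is nilpotent. It tends to $T$ as $\varepsilon\to0$.

The subspace $\C^k\otimes L_n$ reduces $T_1$, and the restriction is a cyclic nilpotent matrix. Its invariant subspaces form a chain that includes each $\C^k\otimes L_i$. If $E$ is invariant for $T_1$, its projection to $\C^k\otimes L_n$ therefore lies between $\C^k\otimes L_{i-1}$ and $\C^k\otimes L_i$ for some $1\leq i\leq n$. Since $E\supseteq(1\otimes S)E$, we obtain
\begin{equation}\label{sandwich}
\C^k\otimes L_{i-2}\subseteq E\subseteq\C^k\otimes(L_i+L_n^\perp).
\end{equation}

The same argument is valid in the Hilbert space ultrapower of $\Hs$, with $L_n^\perp$ replaced by its ultrapower. A sequence of projections with $\norm{p_j^\perp T'p_j}\to0$ defines a $T'$-invariant projection on that space. So (\ref{sandwich}) gives an index $i$ such that, for all $\xi\in\Hs$,
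$$\lim_{j\to\omega}\norm{(p_j-Q(L_{i-2}))\xi}^2\leq\langle(Q(L_i+L_n^\perp)-Q(L_{i-2}))\xi,\xi\rangle.$$
Since $\varphi$ is a sum of vector functionals, $\lim_\omega d(p_j,Q(L_{i-2}))^2\leq5\delta$. Hence $\rho(T',\{Q(L_i)\}_i)\leq\sqrt{5\delta}$. By Proposition \ref{densebh}, Lemma \ref{narrow} applies.

It is classical that the invariant subspaces of a unicellular operator are hyperinvariant. Indeed, let $W$ commute with it, with $\norm{W}<1/2$. An invariant subspace $E$ is comparable with $(1+W)E$, so it is invariant for $1+W$ or for its inverse. Each of these operators is a norm limit of polynomials in the other.
\end{proof}

\section{Free Products}

All the algebras in this section are tracial and have separable predual.

\begin{teo}\label{free}
Let $\M=\mathcal{N}*\mathcal{D}$, where $\mathcal{N}$ is a $\mathrm{II}_1$ factor and $\mathcal{D}$ is diffuse. For a typical $T\in\Q(\M)$ the trace is an order isomorphism of $\Lat(T)$ onto $[0,1]$, and $\Lat(T)=\Hlat(T)$.
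\end{teo}

This includes the free group factors, because $L(\mathbb{F}_n)\cong\mathcal{R}*L(\mathbb{F}_{n-1})$ for $2\leq n\leq\infty$ \cite{Dy}. With the next section in mind, we work in a more general setting. Let $\M$ be a $\mathrm{II}_1$ factor of the form
\begin{equation}\label{setting}
\M=\mathcal{N}*_Z(Z\ot\mathcal{D}),\qquad\mathcal{N}\supseteq\mathcal{N}_0\ot W^*(w)\ot Z.
\end{equation}
Here $Z$ is abelian, $\mathcal{D}$ is diffuse, $\mathcal{N}_0$ is a $\mathrm{II}_1$ factor, and $w$ is self-adjoint with the uniform distribution on $[0,1]$. Tensor products carry the product trace. The factors of Theorem \ref{free} have this form with $Z=\C$, since $\mathcal{N}$ contains $\mathcal{R}\ot\mathcal{R}$.

Fix a unital copy $F\subset\mathcal{N}_0$ of $M_k(\C)$, $k\geq2$, and let $B=F\otimes Z$. The algebra $F*\mathcal{D}$ is a $\mathrm{II}_1$ factor \cite{Ue}, so it equals $F\otimes\mathcal{P}$ for a $\mathrm{II}_1$ factor $\mathcal{P}$. By associativity of amalgamated free products,
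\begin{equation}\label{afp}
\M=\mathcal{N}*_B\big(Z\ot(F*\mathcal{D})\big)=\mathcal{N}*_B(B\ot\mathcal{P}).
\end{equation}
Fix a Haar unitary $u\in\mathcal{P}$ and write $E=E_{B^\omega}$. For $h\in B^\omega$ with $0\leq h\leq1$ define
$$\sigma(h):=1_{(0,\infty)}(w-h).$$
Since $w$ commutes with $B^\omega$ and is independent of it, $E(\sigma(h))=1-h$. If positive contractions $h_n\in B$ represent $h$, then the projections $\sigma(h_n)$ represent $\sigma(h)$, because $w-h_n$ has a density bounded by $1$. Let $\Sigma_B$ and $\Sigma_Z$ be the sets of all $\sigma(h)$ with $h\in B$ and with $h\in Z$, respectively.

Our aim is to approximate the Jordan block of $F$ by nilpotent operators whose invariant projections are close to $\Sigma_Z$. We first show that the projections commuting with $u$ are in general position with respect to $\mathcal{N}$. The proof combines Popa's asymptotic orthogonality argument \cite{Po} with the projections onto words with a prescribed last letter, a device familiar from Linnell's work on free groups \cite{Li}.

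\begin{lem}\label{general}
Let $p\in\{u\}'\cap\M^\omega$ and $y\in\mathcal{N}^\omega$ be projections with $E(p)+E(y)\leq1$. Then $p\wedge y=0$.
\end{lem}

\begin{proof}
Put $\mathcal{A}_1=\mathcal{N}^\omega$ and $\mathcal{A}_2=\{u\}'\cap\M^\omega$. Both contain $B^\omega$, and we claim that they are free over it.

Let $\mathcal{L}\subset L^2(\M)$ be the closed span of the reduced words of (\ref{afp}) that begin with a letter from $\mathcal{N}$. We have $\mathcal{L}u=\mathcal{L}$ and $u^j\mathcal{L}\perp\mathcal{L}$ for $j\neq0$. So the spaces $u^j\mathcal{L}u^{-j}$ are mutually orthogonal. If $(x_n)\in\mathcal{A}_2$, then the components of $x_n$ in these spaces have the same limiting norm along $\omega$, which must be zero. The same holds for the words that end with a letter from $\mathcal{N}$. Hence $\mathcal{A}_2\ominus B^\omega\subseteq\mathcal{X}_2$. Clearly $\mathcal{A}_1\ominus B^\omega\subseteq\mathcal{X}_1$, and Theorem \ref{HI} gives the claim.

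Let $v=p\wedge y$ and let $q\geq v$ be the support of $E(v)$. Put $y_1=y\wedge q\in\mathcal{A}_1$, $p_1=p\wedge q\in\mathcal{A}_2$ and $v'=q-(p_1\vee y_1)$. On $L^2(\mathcal{A}_1*_{B^\omega}\mathcal{A}_2)$ we have $1=E+R_1+R_2$, where $R_i$ is the projection onto the reduced words whose last letter is in $\mathcal{A}_i$. Left multiplication by $p_1$ commutes with $R_1$, so
$$v'R_1(v)=v'R_1(p_1v)=v'p_1R_1(v)=0.$$
Using $y_1$ in the same way we get $v'R_2(v)=0$. Since $v'v=0$, it follows that $v'E(v)=0$, and hence $v'=v'q=0$. Therefore
$$\tau(v)=\tau(p_1)+\tau(y_1)-\tau(q)\leq\tau\big(q(E(p)+E(y)-1)\big)\leq0.\qedhere$$
\end{proof}

\begin{lem}\label{angle}
For every $\delta>0$ there is $c\in(0,\delta)$ with the following property. Let $p\in\M^\omega$ and $\sigma\in\mathcal{N}^\omega$ be projections with $\norm{p^\perp up}_2\leq c$ and $\norm{E(p)-E(\sigma)}_1\leq c$. Then there is a projection $p'\leq p$ with $\tau(p-p')\leq\delta$ and $p'\sigma p'\geq c^2p'$.
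\end{lem}

\begin{proof}
Suppose that this fails for $c=1/n$ and all large $n$. The corresponding projections satisfy $\tau(p(1-p\sigma p)^n)\geq\delta(1-n^{-2})^n>\delta/2$. Choose one suitable term from the representing sequences for each $n$. This gives projections $p_n\in\M$ and $\sigma_n\in\mathcal{N}$ with
$$\norm{p_n^\perp up_n}_2\to0,\quad\norm{E_B(p_n-\sigma_n)}_1\to0,\quad\tau(p_n(1-p_n\sigma_np_n)^n)>\delta/2.$$
Then $p=(p_n)$ is invariant for the unitary $u$ in a finite algebra, so it commutes with $u$. For $\sigma=(\sigma_n)$ we have $E(p)=E(\sigma)$ and $\tau(p(1-p\sigma p)^m)\geq\delta/2$ for every $m$. Thus $\tau(p\wedge\sigma^\perp)\geq\delta/2$, which contradicts Lemma \ref{general}.
\end{proof}

To use this lemma we have to match the two conditional expectations. We do it with a similarity from $B^\omega$, chosen by a minimization in the manner of Kempf and Ness \cite{KN}. Let $\chi(s)=\min\{1,\max\{0,s\}\}$.

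\begin{lem}\label{balance}
Given a projection $p\in\M^\omega$ and $r,c>0$, there is a self-adjoint $h\in B^\omega$ such that $\norm{E(e^h\cdot p)-1+\chi(h/r)}_1\leq c$.
\end{lem}

\begin{proof}
Let $\beta(s)=\int_0^s(1-\chi(t/r))\,dt$. On the self-adjoint part of $B^\omega$ consider the norm continuous function
$$\Phi(h)=\tfrac12\tau\big(\log(pe^{2h}p+p^\perp)\big)-\tau(\beta(h)).$$
By operator concavity of the logarithm, the first term is at least $\tau(ph)\geq-\tau(h_-)$. Also $\beta(s)\leq r/2-s_-$. Hence $\Phi\geq-r/2$. Ekeland's variational principle \cite{Ek} gives $h$ such that $\Phi(h')\geq\Phi(h)-c\norm{h'-h}$ for all $h'$.

For $a=a^*\in B^\omega$ and real $t$, let $h_t=\frac12\log(e^he^{2ta}e^h)$. By operator monotonicity of the logarithm, $\norm{h_t-h}\leq|t|\norm{a}$. Differentiating under the trace,
$$\frac{d}{dt}\Big|_{t=0}\Phi(h_t)=\tau\big(a(e^h\cdot p)\big)-\tau\big(a\beta'(h)\big).$$
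This has modulus at most $c\norm{a}$ for every $a$, which is the assertion.
\end{proof}

\begin{prop}\label{rigid}
Let $\delta>0$. For every sufficiently large $l$ there are $r>0$ and a Jordan block $J_l\in\mathcal{P}$ of order $l$ such that the nilpotent operator $S=e^{rw}J_le^{-rw}$ satisfies $\rho(S,\Sigma_B)\leq\sqrt{5\delta}$.
\end{prop}

Note that $S$ commutes with $B$.

\begin{proof}
Take $c$ from Lemma \ref{angle}, and choose $r$ with $r^{-1/2}+c^{-2}e^{-2\sqrt r}\leq\delta$. The unitary $u$ is within $2\pi/l$ of the cyclic shift of a system of $l\times l$ matrix units in $\mathcal{P}$. For large $l$, their Jordan block satisfies $\norm{J_l-u}_2\leq c$.

Let $p\in\M^\omega$ be invariant for $S$. Apply Lemma \ref{balance} to $e^{-rw}\cdot p$ to obtain $h$, and put
$$V=e^{rw-h},\qquad p_1=V^{-1}\cdot p,\qquad\sigma=\sigma(\chi(h/r))=1_{(0,\infty)}(rw-h).$$
Since $h$ commutes with $J_l$, the projection $p_1$ is invariant for $J_l$, so $\norm{p_1^\perp up_1}_2\leq c$. By the choice of $h$, $\norm{E(p_1)-E(\sigma)}_1\leq c$. Lemma \ref{angle} gives $p_2\leq p_1$ with $\tau(p_1-p_2)\leq\delta$ and $p_2\sigma p_2\geq c^2p_2$.

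The projection $\sigma_0=1_{(0,\sqrt r]}(rw-h)$ has trace at most $r^{-1/2}$. Let $p_3=p_2\wedge\sigma_0^\perp$. For $\xi$ in the range of $p_3$,
$$\norm{\sigma V\xi}\geq ce^{\sqrt r}\norm{\xi}\qquad\text{and}\qquad\norm{\sigma^\perp V\xi}\leq\norm{\xi}.$$
Thus $\norm{\sigma^\perp(V\cdot p_3)}\leq c^{-1}e^{-\sqrt r}$. As $V\cdot p_3\leq p$, we get
$$\tau(\sigma^\perp p)\leq\tau(p_1-p_3)+c^{-2}e^{-2\sqrt r}\leq2\delta.$$
Therefore $\norm{p-\sigma}_2^2=\tau(\sigma)-\tau(p)+2\tau(\sigma^\perp p)\leq5\delta$, and property (d) applies.
\end{proof}

The operator $J[\varepsilon S]$ is close to $J$, and its invariant projections are close to $\Sigma_B$. A second, much smaller, perturbation will take us from $\Sigma_B$ to $\Sigma_Z$.

\begin{prop}\label{twostep}
Let $J$ be the Jordan block of $F$. For every $\delta_0>0$ there is a nilpotent $T\in\M$ with $\norm{T-J}<\delta_0$ and $\rho(T,\Sigma_Z)<\delta_0$.
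\end{prop}

\begin{proof}
Choose $\delta>0$ with $\delta+\sqrt{3\delta}<\delta_0$. By Proposition \ref{rigid} there is $S=e^{rw}J_le^{-rw}$ with $l>\delta^{-2}$ and $\rho(S,\Sigma_B)<\delta$. Fix $\varepsilon>0$ with $\varepsilon\norm{S}<\delta_0$, and let $T_1=J[\varepsilon S]$. By (\ref{root}) and (b), $\rho(T_1,\Sigma_B)<\delta$.

There is an invertible $Y\in F'\cap\M$ with $\varepsilon S=YJ_lY^{-1}$. Hence $T_1=Y\tilde JY^{-1}$, where $\tilde J=J[J_l]$ is the Jordan block of the algebra $\tilde F\cong M_{kl}(\C)$ generated by $F$ and the matrix units of $J_l$. Let $q_j$ be the projection onto $\ker\tilde J^j$. When $k$ divides $j$, this projection commutes with $F$.

The algebra $\tilde F$ is unitarily conjugate in $\M$ to a subalgebra of $\mathcal{N}_0$. So Proposition \ref{rigid}, with $kl$ in place of $k$, gives an abelian von Neumann algebra $A\subset\tilde F'\cap\M$ and nilpotent operators $S_n\in\tilde F'\cap\M$ such that $\rho(S_n,\mathcal{E})\to0$, where $\mathcal{E}$ is the set of projections of $\tilde F\otimes A$. After rescaling we can assume that $\norm{S_n}\to0$. Then $\tilde J[S_n]\to\tilde J$, and $\rho(\tilde J[S_n],\mathcal{E})\to0$ by (b).

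Let $\mathcal{E}_0$ be the set of projections $\sum_jz_jq_j$, where the $z_j$ are projections of $A$ with sum $1$. The $q_j$ are the only invariant projections of $\tilde J$ in $\tilde F$. Regard the elements of $\mathcal{E}$ as measurable functions with values in the compact set of projections of $\tilde F$. Chebyshev's inequality shows that $d(q,\mathcal{E}_0)\to0$ uniformly as $q\in\mathcal{E}$ and $\norm{q^\perp\tilde Jq}_2\to0$. It follows that $\rho(\tilde J[S_n],\mathcal{E}_0)\to0$.

Let $\mathcal{F}$ be the set of projections of $F'\cap\M$. Given $q=\sum_jz_jq_j\in\mathcal{E}_0$, replace each $q_j$ by $q_{k\lfloor j/k\rfloor}$. The result is a projection $q'\leq q$ in $\mathcal{F}$ with $\tau(q-q')\leq1/l$. Then $Y\cdot q'\in\mathcal{F}$, and $d(Y\cdot q,Y\cdot q')\leq l^{-1/2}<\delta$, because the action of $Y$ preserves order and trace. By (a) and (c), for large $n$ the nilpotent operator $T=Y\tilde J[S_n]Y^{-1}$ satisfies
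$$\norm{T-J}<\delta_0,\qquad\rho(T,\Sigma_B)<\delta,\qquad\rho(T,\mathcal{F})<2\delta.$$

Suppose finally that a projection $p$ is within $\delta$ of $\sigma(h)\in\Sigma_B$ and within $2\delta$ of $f\in\mathcal{F}$. Then $h_0=1-E_B(f)$ is a positive contraction in $Z$, and $\norm{h-h_0}_2=\norm{E_B(f-\sigma(h))}_2\leq3\delta$. Since $h$ and $h_0$ commute,
$$\norm{\sigma(h)-\sigma(h_0)}_2^2=\norm{h-h_0}_1\leq3\delta.$$
Hence $\rho(T,\Sigma_Z)\leq\delta+\sqrt{3\delta}<\delta_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{free}]
Here $Z=\C$, so $\Sigma_Z$ is a chain. All systems of $k\times k$ matrix units in $\M$ are unitarily conjugate. Thus every Jordan operator has the form $XJX^{-1}$ with $J\in\mathcal{N}_0$. By Propositions \ref{dense} and \ref{twostep} and property (c), the hypothesis of Lemma \ref{narrow} holds, with the chains $X\cdot\Sigma_Z$. This proves the first statement.

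For each $n$, consider the set of $T\in\Q$ for which there is a Jordan operator $T_n$ of order greater than $n$ such that $\norm{T-T_n}<1/n$ and $\gamma(T,q)<1/n$ for all $q\in\K(T_n)$. This set is open, and it is dense by Proposition \ref{dense}. Let $T$ belong to all these sets and satisfy the conclusion of Lemma \ref{narrow}. Given $t\in[0,1]$, choose $p_n\in\K(T_n)$ with $\tau(p_n)\to t$. A subsequence converges to the only member of $\Lat(T)$ with trace $t$. This projection is hyperinvariant, because $\gamma(T,p_n)\to0$.
\end{proof}

\section{Operators without Invariant Projections}

Let
$$G=\big\langle a_n,b_n\ (n\geq1)\ \big|\ [a_n,a_m]=[a_n,b_m]=1\ \text{ for }m<n\big\rangle,$$
and let $G_n$ be the subgroup generated by the $a_m$ and $b_m$ with $m\leq n$. Then $G_1=\mathbb{F}_2$ and $G_n=(G_{n-1}\times\langle a_n\rangle)*\langle b_n\rangle$. Each $G_n$ has infinite conjugacy classes, hence so does $G$, and $\M=L(G)$ is a $\mathrm{II}_1$ factor.

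\begin{teo}\label{none}
A typical $T\in\Q(L(G))$ satisfies $\Lat(T)=\{0,1\}$. In particular, it has no non-trivial hyperinvariant subspace.
\end{teo}

\begin{proof}
Fix $n\geq2$. Let $C$ be the abelian subgroup generated by the $a_m$ with $m>n$, and let $G^{(n)}$ be generated by all the generators except $b_n$. The only relations that involve $b_n$ say that it commutes with $C$. Therefore
$$G=G^{(n)}*_C(C\times\langle b_n\rangle),\qquad G^{(n)}\supset G_1\times\langle a_n\rangle\times C.$$
This is the setting (\ref{setting}), with $\mathcal{N}=L(G^{(n)})$, $Z=L(C)$, $\mathcal{N}_0=L(G_1)$ and $a_n=e^{2\pi iw}$. Denote the corresponding set $\Sigma_Z$ by $\Sigma_n$.

The members of $\Sigma_n$ commute with $L(G_{n-1})$. So for each $x\in\M$,
$$\sup_{\sigma\in\Sigma_n}\norm{[x,\sigma]}_2\leq2\norm{x-E_{L(G_{n-1})}(x)}_2\longrightarrow0.$$
By (\ref{lip}), we also have $\sup_{\sigma\in\Sigma_n}\norm{X\cdot\sigma-\sigma}_2\to0$ for each invertible $X\in\M$.

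For $g\in G$ and $\delta>0$, let $\cC(g,\delta)$ be the set of projections $p$ with $\norm{[g,p]}_2\leq\delta$. The set
$$\cO(g,\delta)=\{T\in\Q\,:\,\rho(T,\cC(g,\delta))<\delta\}$$
is open, and we claim that it is dense. Write a given Jordan operator as $XJX^{-1}$ with $J\in L(G_1)$. For large $n$ we have $X\cdot\Sigma_n\subseteq\cC(g,\delta)$. Fix such an $n$. By Proposition \ref{twostep} and (c), there are nilpotent operators $T$ arbitrarily close to $XJX^{-1}$ with $\rho(T,X\cdot\Sigma_n)<\delta$. The claim now follows from Proposition \ref{dense}.

A typical $T$ belongs to $\cO(g,1/m)$ for all $g\in G$ and $m\geq1$. Every $p\in\Lat(T)$ then commutes with $G$. Since $L(G)$ is a factor, $p$ is $0$ or $1$.
\end{proof}

The factor $L(G)$ is generated by the increasing sequence of subfactors $L(G_n)$, and Theorem \ref{free} applies to each of them. So the typical answer is not preserved by inductive limits. The factors of Theorem \ref{free} have no non-trivial central sequences. The factor $L(G)$ has the central sequence $\{a_n\}$, and by Theorems \ref{mcduff} and \ref{none} it is not McDuff. Thus our three behaviors occur in factors for which $\M'\cap\M^\omega$ is respectively trivial, abelian and diffuse, or non-abelian. We have proved the correspondence in full generality only in the last case.

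\begin{question}
Does the conclusion of Theorem \ref{free} hold in every separable $\mathrm{II}_1$ factor without property $\Gamma$? Does the conclusion of Theorem \ref{none} hold in every separable $\mathrm{II}_1$ factor that has property $\Gamma$ and is not McDuff?
\end{question}

\end{document}
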